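\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}
\title[Fully residually free pro-$p$ groups]{Finitely generated fully residually free\\ pro-$p$ groups are finitely presented}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated fully residually free pro-$p$ group is finitely presented. This is the pro-$p$ version of a theorem of Kharlampovich--Myasnikov and Sela on limit groups. More precisely, such a group is free-by-(torsion-free nilpotent) and of type $FP_\infty$. It also maps onto a free pro-$p$ group with a kernel that is a free pro-$p$ product of abelian groups and a free pro-$p$ group. We compute its cohomological dimension and show that, unless it is abelian, it has negative Euler characteristic and all its non-trivial finitely generated normal subgroups are open.
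\end{abstract}
\maketitle

\section{Introduction}

Abstract limit groups are the finitely generated fully residually free groups. The basic theorem about them, due to O.~Kharlampovich and A.~Myasnikov \cite{KM} and to Z.~Sela \cite{Sela}, is that they are finitely presented. In fact they embed in groups built from free groups by finitely many extensions of centralizers. D.~Kochloukova \cite{Ko} showed later that they are free-by-(torsion-free nilpotent).

A pro-$p$ group $G$ is \emph{fully residually free} if each finite subset of $G$ is mapped injectively by some homomorphism from $G$ to a free pro-$p$ group. We write $\CR$ for the class of finitely generated pro-$p$ groups with this property. As in the abstract case, these groups govern the solutions of equations: the coordinate group of an irreducible algebraic set over a free pro-$p$ group of finite rank lies in $\CR$ \cite[Thm.~2.1]{CKR}. Many Demushkin groups lie in $\CR$ \cite{KZ2,SoZ}, and further examples are constructed in \cite{CKR}.

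The known proofs of the theorem of Kharlampovich--Myasnikov and Sela depend on lengths of words or on limits of actions on trees, and they do not carry over to pro-$p$ groups. For this reason Kochloukova and P.~Zalesskii \cite{KZ1} took the embedding property as a definition. They introduced the class $\mathcal{L}$ of finitely generated subgroups of iterated pro-$p$ extensions of centralizers. They proved that the groups in $\mathcal{L}$ are free-by-(torsion-free poly-procyclic), of type $FP_\infty$, of finite cohomological dimension and of non-positive Euler characteristic, and that in the non-abelian ones every non-trivial finitely generated normal subgroup is open. Further properties were found in \cite{SnZ}. They left open whether $\mathcal{L}$ contains $\CR$; see also \cite{SoZ}. As far as we are aware, it was not known whether the groups in $\CR$ are finitely presented, or whether they have finite cohomological dimension.

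In this paper we prove all these properties for the class $\CR$ itself, most of them in a sharper form. No relation between $\CR$ and $\mathcal{L}$ is used or claimed.

\medskip
{\bf Theorem.} {\it Let $G$ be a non-trivial finitely generated fully residually free pro-$p$ group. Then
\begin{enumerate}
\item $G$ is free-by-(torsion-free nilpotent);
\item $G$ is of type $FP_\infty$; in particular $G$ and all its finitely generated subgroups are finitely presented;
\item up to conjugacy $G$ has only finitely many non-procyclic maximal abelian subgroups $A_1,\dots,A_s$, they have finite ranks $r_1,\dots,r_s$, and
$$G=K\rtimes F,\qquad K=E\amalg\coprod_{j=1}^s\ \coprod_{g\in\Omega_j} g(A_j\cap K)g^{-1},$$
where $E$ and $F$ are free pro-$p$ groups, $A_j\cap K\simeq\BZ_p^{r_j-1}$ and $\Omega_j$ is a closed set of coset representatives of $A_jK$ in $G$;
\item $\cd G=\max\{2,r_1,\dots,r_s\}$ unless $G$ is free pro-$p$;
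\item $\chi(G)\le 0$, with equality if and only if $G$ is abelian;
\item if $G$ is non-abelian then every non-trivial finitely generated normal subgroup of $G$ is open.
\end{enumerate}}

\medskip
Parts (1) and (2) are proved in Section \ref{sec:fp}, parts (3) and (4) in Section \ref{sec:cd}, and parts (5) and (6) in Section \ref{sec:euler}. If all abelian subgroups of $G$ are procyclic, then (3) says that $G$ is free-by-free.

The proof has two parts. The first is an approximation theorem (Theorem \ref{approx}): the normalized dimension of a finitely generated $\BF_p[[G]]$-module is already attained on a free quotient of $G$. This is not a continuity statement, because the kernels of the maps onto free groups do not tend to $1$ in $G$. We argue by transfinite induction along the derived series of the free quotients. The induction needs coefficients in $\BZ_p$, where the usual normalized dimensions are not monotone, and so in Section \ref{sec:dim} we construct a weighted dimension that is.

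In the second part we take a normal subgroup $B$ such that the dimension of the augmentation ideal is attained on $G/B$. We show that $B$ has enough derivations to act on a profinite affine space with abelian stabilizers. Filtering the functions on this space by degree, we compute the higher cohomology of $B$. We then apply this twice, with $G/B$ nilpotent and with $G/B$ free.

Several ideas come from earlier work. For $G=\BZ_p^n$ the approximation theorem is close to results of Monsky \cite{Mo} and Chai \cite{Ch}. The use of ranks along the derived series goes back to Romanovskii's rigid groups \cite{Ro}, and the weights in Section \ref{sec:dim} resemble those in the $p$-deficiency of Schlage-Puchta \cite{SP}. Section \ref{sec:affine} is a cohomological substitute for the passage from derivations to trees in \cite{DD}. Subgroups on which cocycles become inner were studied for abstract groups by Peterson and Thom \cite{PT}. The deduction of type $FP_\infty$ and of the formula for $\chi(G)$ from (1) follows \cite{KZ1}. For abstract groups, free kernels were recently obtained from rank conditions in \cite{FS}, for residually poly-$\BZ$ groups of dimension two, and in \cite{TI}, for parafree groups. Abstract subgroups of free pro-$p$ groups are studied in \cite[Section 8]{Pron}. The last three papers are not used here.

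\section{Preliminaries}

We write $k=\BF_p$. Subgroups and submodules are closed, and homomorphisms and derivations are continuous. Modules are profinite left modules, except for the discrete coefficient modules of cohomology groups. The letter $G$ always denotes a finitely generated pro-$p$ group, and a $G$-module is a $\BZ_p[[G]]$-module. We write $W_N$ for the coinvariants of a subgroup $N$ on $W$, and $\ell(A)=\log_p|A|$ for a finite $p$-group $A$. For a profinite space $X$, let $C(X)=C(X,k)$ be the space of continuous functions $X\to k$. Standard facts can be found in \cite{NSW,RZ}.

Let $I(G)$ and $\tilde I(G)$ be the augmentation ideals of $k[[G]]$ and $\BZ_p[[G]]$. For $N$ normal in $G$ there is an exact sequence
\begin{equation}\label{magnus}
0\to H_1(N,k)\to I(G)_N\to k[[G/N]]\to k\to 0,
\end{equation}
in which the first map is induced by $h\mapsto h-1$. There is a similar sequence over $\BZ_p$. If $F$ is free pro-$p$ of rank $d$, then $I(F)$ and $\tilde I(F)$ are free of rank $d$ over $k[[F]]$ and $\BZ_p[[F]]$ respectively. For $H\le G$ we let $I(H,G)\simeq k[[G]]\hot_{k[[H]]}I(H)$ be the left ideal generated by $I(H)$.

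\begin{theorem}[{\cite{La}, \cite[Thm.~C]{AB}, \cite[Thm.~2.1]{BLLS}}]\label{harris}
Let $Q$ be a torsion-free $p$-adic analytic pro-$p$ group. Then $\cd Q<\infty$, and $k[[Q]]$ and $\BZ_p[[Q]]$ are Noetherian domains. There is a chain of open normal subgroups $U_n$ with trivial intersection such that
$$\dim_k W_{U_n}/[Q:U_n]\longrightarrow \rk W$$
for every finitely generated $k[[Q]]$-module $W$. Here $\rk$ denotes the rank over the division ring of fractions of $k[[Q]]$.
\end{theorem}

Let $\CA$ be the class of pro-$p$ groups that are residually (torsion-free $p$-adic analytic). If $G/N\in\CA$, then the normal subgroups containing $N$ with torsion-free analytic quotient form a downward directed family with intersection $N$.

\begin{lemma}\label{soluble}
Let $F$ be a free pro-$p$ group of finite rank $d$, with derived series $F^{(m)}$. Then $F/F^{(m)}\in\CA$ for all $m$.
\end{lemma}
\begin{proof}
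Suppose that $F/R\in\CA$. By (\ref{magnus}) over $\BZ_p$, the map $g\mapsto(g-1,gR)$ embeds $F/[R,R]$ in $\BZ_p[[F/R]]^d\rtimes F/R$. The latter group is an inverse limit of groups $\BZ_p[Q/U]^d\rtimes Q$, with $Q$ torsion-free analytic and $U$ open and normal in $Q$. So it lies in $\CA$, and the lemma follows by induction.
\end{proof}

\begin{lemma}\label{csa}
Let $G\in\CR$. Then $G$ is residually (torsion-free nilpotent). Every non-trivial element of $G$ lies in a unique maximal abelian subgroup, and this subgroup is its own normalizer.
\end{lemma}
\begin{proof}
Free pro-$p$ groups are residually (torsion-free nilpotent) and their subgroups are free. Hence they satisfy the implications
$$b\ne1,\ [a,b]=[b,g]=1\ \Rightarrow\ [a,g]=1,\qquad [a,gag^{-1}]=1\ \Rightarrow\ [a,g]=1.$$
All these properties pass to $G$, and they imply the lemma.
\end{proof}

\begin{theorem}[{\cite[Section 4]{Me}, \cite[(1.6.15)]{NSW}}]\label{freeprod}
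(a) Let $\Pi$ be the free pro-$p$ product of copies of a pro-$p$ group $A$ indexed by a profinite space $\Omega$. Then restriction gives $H^n(\Pi,k)\simeq C(\Omega,H^n(A,k))$ for $n\ge1$.

(b) A homomorphism of pro-$p$ groups is an isomorphism if it induces a bijection on $H^1(-,k)$ and an injection on $H^2(-,k)$.
\end{theorem}

\section{A monotone dimension for $\BZ_p[[G]]$-modules}\label{sec:dim}

Put $c=1/(4p)$. For a finitely generated $\BZ_p$-module $A$ define
\begin{equation}\label{psi}
\psi(A)=\sum_{v\ge0}c^v\dim_k(p^vA/p^{v+1}A)=(1-c)\sum_{v\ge1}c^{v-1}\ell(A/p^vA).
\end{equation}
Thus $\psi(A)=\dim_kA$ if $pA=0$. For modules killed by $p^f$, the two vectors $(\psi(A/p^vA))_{v\le f}$ and $(\ell(A/p^vA))_{v\le f}$ are related by a fixed invertible linear map. If $\pi:A'\to A$ is a surjection of such modules, then
\begin{equation}\label{compare}
c^f\,\ell(\ker\pi)\le\psi(A')-\psi(A)\le\ell(\ker\pi).
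\end{equation}

\begin{lemma}\label{monotone}
Let $P$ be a group of order $p$ and $A$ a finitely generated $\BZ_p[P]$-module. Then $\psi(A)\le p\,\psi(A_P)$.
\end{lemma}
\begin{proof}
For a matrix $X$ over $\BZ_p$ with non-zero elementary divisors $p^{e_1},p^{e_2},\dots$ put
$$\|X\|=\sum_jc^{e_j}=(1-c)^2\sum_{f\ge1}c^{f-1}\,\ell(\text{image of }X\text{ modulo }p^f).$$
The second expression shows that $\|X+Y\|\le\|X\|+\|Y\|$. By the first, $\|\cdot\|$ is additive on block diagonal matrices, $\|pX\|=c\|X\|$, the number $\|X\|$ is at most the rank of $X$, and $\|X\|\ge1$ if $X\not\equiv0\pmod p$. A module with $n$ generators and relation matrix $X$ has $\psi=(n-\|X\|)/(1-c)$.

Now let $X$ be a matrix over $\BZ_p[P]$. Let $\tilde X$ and $X_0$ be the matrices over $\BZ_p$ obtained from it by the regular representation and by the augmentation. We have to show that $\|\tilde X\|\ge p\|X_0\|$, and we induct on the size of $X$. The case of a zero or empty matrix is clear. Dividing by a power of $p$, we may assume that $X\not\equiv0\pmod p$. Since $k[P]\simeq k[t]/(t^p)$, row and column operations bring $X$ to the form
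$$X=\begin{pmatrix}x&pY\\ pY'&X'\end{pmatrix},\qquad x\in\BZ_p[P]\setminus p\BZ_p[P].$$
If $x$ is a unit we may arrange that $Y$ and $Y'$ vanish. Then $\|\tilde X\|=p+\|\tilde X'\|$ and $\|X_0\|=1+\|X'_0\|$, and we are done by induction.

Otherwise $x_0\in p\BZ_p$. The first row and column of $X_0$ are then divisible by $p$, so $\|X_0\|\le\|X'_0\|+2c$. The two off-diagonal blocks of $\tilde X$ are divisible by $p$ and have rank at most $p$. Since $1-2pc=2pc$, we get
$$\|\tilde X\|\ge1+\|\tilde X'\|-2pc\ge p\|X'_0\|+2pc\ge p\|X_0\|.\qedhere$$
\end{proof}

For a finitely generated $G$-module $W$ and a normal subgroup $N$ of $G$ put
$$\delta_N(W)=\inf_U\frac{\psi(W_U)}{[G:U]},$$
where $U$ runs over the open normal subgroups containing $N$. By Lemma \ref{monotone} the ratio does not increase as $U$ decreases. So the infimum is a limit, and it is attained at $U=N$ if $N$ is open. We have $\delta_{N'}\le\delta_N$ for $N'\le N$. By compactness,
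\begin{equation}\label{continuity}
\delta_{\bigcap N_\alpha}(W)=\inf_\alpha\delta_{N_\alpha}(W)
\end{equation}
for every downward directed family $\{N_\alpha\}$. We also put
$$a_{v,N}(W)=\frac{\delta_N(W/p^{v+1}W)-\delta_N(W/p^vW)}{c^v}=\lim_U\frac{\dim_k(p^vW_U/p^{v+1}W_U)}{[G:U]}.$$
These numbers do not increase when $v$ grows or when $W$ is replaced by a quotient, and $\delta_N(W)=\sum_vc^va_{v,N}(W)$.

\begin{lemma}\label{integral}
(a) If $G/N\in\CA$, then every $a_{v,N}(W)$ is an integer. In particular $\delta_N(W)$ is an integer if $pW=0$.

(b) Let $Q=G/N$ be torsion-free analytic, and let $M\le W$ be a submodule with $a_{v,N}(W)=a_{v,N}(W/M)$ for all $v$. Then every $G$-homomorphism $W\to\BZ_p[[Q]]$ kills $M$.
\end{lemma}
\begin{proof}
By (\ref{continuity}) we may assume in both parts that $Q=G/N$ is torsion-free analytic. Taking coinvariants, we may assume that $N=1$. Apply Theorem \ref{harris} to an exact sequence $0\to X'\to k[[Q]]^r\to X\to0$. It gives $\ell(H_1(U_n,X))=o([Q:U_n])$ for finitely generated $k[[Q]]$-modules $X$, and hence for all finitely generated modules of finite exponent. So $\lim_n\ell(X_{U_n})/[Q:U_n]$ is additive on short exact sequences of such modules. Therefore $a_{v,1}(W)=\rk(p^vW/p^{v+1}W)$, which proves (a).

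Let $W[p]$ be the kernel of $p$ on $W$. By the snake lemma, the function $\rho(W)=\rk(W/pW)-\rk(W[p])$ is additive on finitely generated modules. It vanishes on modules of finite exponent. For large $v$ the module $p^vW$ has no $p$-torsion, so $\rho(W)=\rho(p^vW)=a_{v,1}(W)\ge0$. In (b) we thus have $\rho(M)=0$. If $m\in M$ had non-zero image in the domain $\BZ_p[[Q]]$, it would generate a free submodule, and then $\rho(M)\ge1$.
\end{proof}

\section{Approximation by free quotients}\label{sec:approx}

In this section $i$ runs over a set with an ultrafilter, and $\varepsilon_i$ are positive numbers with $\lim\varepsilon_i=0$. Limits in $i$, the symbol $o(\cdot)$ and the words ``almost all'' refer to the ultrafilter.

A family $(M_i)$ of submodules of a module $M$ \emph{exhausts} $M$ if, for each open submodule $M'$ of $M$, we have $M_i+M'=M$ for almost all $i$. This property passes to homomorphic images. A family $(K_i)$ of normal subgroups of $G$ \emph{dominates} a normal subgroup $N$ if
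$$\lim_i\delta_{K_i}(W/M_i)\le\delta_N(W/M)$$
whenever $W$ is a finitely generated $G$-module of finite exponent, $M$ is a submodule of $W$ and $(M_i)$ exhausts $M$. Note that $M$ need not be finitely generated. Taking $M=0$ we get in particular $\lim\delta_{K_i}(W)\le\delta_N(W)$.

\begin{lemma}\label{formal}
(a) The constant family $(G)$ dominates $G$.

(b) If $(K_i)$ dominates $N$ and $K_i'\le K_i$ for almost all $i$, then $(K_i')$ dominates $N$.

(c) A family that dominates all members of a chain of normal subgroups dominates their intersection.
\end{lemma}
\begin{proof}
The kernel of $M\to W_G$ is open in $M$, so $(W/M_i)_G=(W/M)_G$ for almost all $i$. This gives (a). Part (b) is clear, and (c) follows from (\ref{continuity}).
\end{proof}

Let $P_i$ be finite $p$-groups of bounded order and let $n_i$ be positive numbers. Call a family $(D_i)$ of finite $\BZ_p[P_i]$-modules \emph{almost free} if the Tate cohomology groups satisfy $\ell(\widehat H^q(P_i,D_i))=o(n_i)$ for every $q\in\BZ$. Put
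$$e(D_i)=|P_i|\,\ell((D_i)_{P_i})-\ell(D_i).$$

\begin{lemma}\label{almostfree}
(a) Let $0\to D_i'\to D_i\to D_i''\to0$ be exact. If two of the three families are almost free, so is the third. If $(D_i'')$ is almost free, then $e(D_i)=e(D_i')+e(D_i'')+o(n_i)$.

(b) If $pD_i=0$, then $(D_i)$ is almost free if and only if $e(D_i)=o(n_i)$.

(c) If $p^fD_i=0$ and $e(D_i/p^vD_i)=o(n_i)$ for all $v\le f$, then $(D_i)$ is almost free.
\end{lemma}
\begin{proof}
Part (a) follows from the long exact sequences, since $H_1=\widehat H^{-2}$. For (b), let $D_i'$ be the kernel of a minimal free cover of $D_i$ over $k[P_i]$. It has dimension $e(D_i)$ and is generated by $\dim_kH_1(P_i,D_i)$ elements. Moreover $\widehat H^q(P_i,D_i)\simeq\widehat H^{q+1}(P_i,D_i')$. As $|P_i|$ is bounded, both implications follow. For (c), suppose that $(D_i/p^vD_i)$ is almost free. By (a) we have $e(p^vD_i/p^{v+1}D_i)=o(n_i)$. So $(D_i/p^{v+1}D_i)$ is almost free by (b) and (a).
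\end{proof}

\begin{prop}\label{step}
Let $N'<N$ be normal subgroups of $G$ with $[N:N']=p$. Suppose that $(K_iN)$ dominates $N$ and that $K_i\cap N\le N'$ for almost all $i$. Then $(K_iN')$ dominates $N'$.
\end{prop}
\begin{proof}
Passing to $G/N'$ and to $N'$-coinvariants, we may assume that $N'=1$. Then $N=Z=\langle z\rangle$ is central of order $p$, and we may assume that $K_i\cap Z=1$ for all $i$. Fix an open normal subgroup $U$ with $U\cap Z=1$, and regard it also as a subgroup of $G/Z$. For a $G$-module $X$ put
$$X^\sharp=\BZ_p[[G/Z]]\otimes_{\BZ_p[[U]]}X=\bigoplus_{g\in G/UZ}g\otimes X.$$
This functor is exact and preserves finite generation and exhausting families.

\medskip
{\bf Claim 1.} The family $(K_i\cap U)$ dominates $1$.

\medskip
If $L\ge Z$ is open and normal, then $(X^\sharp)_L$ is a direct sum of $[G:UL]$ copies of the abelian group $X_{L\cap U}$. So $\delta_L(X^\sharp)=[G:U]\,\delta_{L\cap U}(X)$ for finitely generated $X$. By (\ref{continuity}) this holds for all normal subgroups $L\ge Z$. Applying it to $L=K_iZ$ and $L=Z$, we see that $(K_iZ\cap U)$ dominates $Z\cap U=1$. The claim follows from Lemma \ref{formal}(b).

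\medskip
Now let $W$, $M$ and $M_i$ be as in the definition of domination, with $p^fW=0$. Put $Y=W/M$ and $Y_i=W/M_i$. Let $\mathfrak j$ be the ideal generated by $p$ and $z-1$; it acts nilpotently on $Y$. For $v\le f$ and $j\ge0$ put $\bar Y=Y/p^vY$ and consider the finitely generated modules
\begin{equation}\label{pairs}
X=\mathfrak j^j\bar Y/\mathfrak j^{j+1}\bar Y\ \subseteq\ X'=\bar Y/\mathfrak j^{j+1}\bar Y.
\end{equation}
Since $Z$ acts trivially on $X$, there is a homomorphism of $G/Z$-modules
$$\theta:X\to X'^\sharp,\qquad \theta(x)=\sum_{g\in G/UZ}g\otimes g^{-1}x.$$
Let $\mathcal S$ be the finite set of $G/Z$-modules consisting of all the modules $X'^\sharp$ and $\coker\theta$ and of their reductions modulo powers of $p$. By (\ref{continuity}) there are open normal subgroups $L_i\ge K_i$ with $L_i\cap Z=1$ such that
$$\delta_{L_i\cap U}(Y_i)\le\delta_{K_i\cap U}(Y_i)+\varepsilon_i,\qquad \delta_{L_iZ}(S)\le\delta_{K_iZ}(S)+\varepsilon_i\quad(S\in\mathcal S).$$
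Put $H_i=L_i\cap U$, $P_i=L_i/H_i$ and $n_i=[G:H_i]$. Note that $|P_i|\le[G:U]$.

\medskip
{\bf Claim 2.} For $S\in\mathcal S$ the family $(S_{H_i})$ is almost free.

\medskip
We have $\delta_Z(S)\le\delta_{H_iZ}(S)\le\delta_{L_iZ}(S)$, and the last term tends to $\delta_Z(S)$ by hypothesis. The group $Z$ acts trivially on $S$ and meets $L_i$ trivially. Hence $|P_i|\,\psi(S_{L_i})-\psi(S_{H_i})=o(n_i)$. The same holds for every $S/p^vS$, so $e(S_{H_i}/p^vS_{H_i})=o(n_i)$ for all $v$. Now apply Lemma \ref{almostfree}(c).

\medskip
{\bf Claim 3.} $\lim\,(\delta_{L_i}(Y)-\delta_{H_i}(Y))=0$.

\medskip
In the notation of (\ref{pairs}), the $j$th factor $D_i$ of the $\mathfrak j$-adic filtration of $\bar Y_{H_i}$ is the image of $X_{H_i}\to X'_{H_i}$. The kernel of this map is $G$-invariant. So it equals the kernel of the map
$$X_{H_i}\to(X'^\sharp)_{H_i}=\bigoplus_gg\otimes X'_{H_i}$$
induced by $\theta$. We obtain exact sequences
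$$0\to D_i\to(X'^\sharp)_{H_i}\to(\coker\theta)_{H_i}\to0.$$
By Claim 2 the family $(D_i)$ is almost free. Since $pD_i=0$, we have $e(D_i)=o(n_i)$. By Lemma \ref{almostfree}(a) it follows that $e(\bar Y_{H_i})=o(n_i)$. This holds for every $v\le f$, and (\ref{psi}) gives the claim.

\medskip
Finally, $\delta_1(Y)\le\delta_{H_i}(Y)\le\delta_{H_i}(Y_i)$, and the last term tends to $\delta_1(Y)$ by Claim 1. By (\ref{compare}) the kernel of $(Y_i)_{H_i}\to Y_{H_i}$ has length $o(n_i)$. It maps onto the kernel of $(Y_i)_{L_i}\to Y_{L_i}$, which therefore has length $o([G:L_i])$. Using (\ref{compare}) again and Claim 3, we get
$$\lim\delta_{K_i}(Y_i)\le\lim\delta_{L_i}(Y_i)=\lim\delta_{L_i}(Y)=\lim\delta_{H_i}(Y)=\delta_1(Y).\qedhere$$
\end{proof}

\begin{prop}\label{kill}
Suppose that $(K_i)$ dominates $N$, that $N\le K_i$, and that $G/N$ and all $G/K_i$ lie in $\CA$. Let $M$ be a submodule of a finitely generated $G$-module $W$ and let $(M_i)$ exhaust $M$. Then for almost all $i$, every $G$-homomorphism $W\to\BZ_p[[G/K_i]]$ that kills $M_i$ also kills $M$.
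\end{prop}
\begin{proof}
Put $Y=W/M$ and $Y_i=W/M_i$. The integers $a_{v,N}(Y)$ do not increase with $v$, so they are constant for $v\ge f$, say. For each $v$ we have $\delta_N(Y/p^vY)\le\delta_{K_i}(Y_i/p^vY_i)$, and by domination the right side tends to the left side. By Lemma \ref{integral}(a), for almost all $i$ we have $a_{v,K_i}(Y_i)=a_{v,N}(Y)$ for all $v\le f$.

Fix such an $i$. Let $K\ge K_i$ be a normal subgroup with $G/K$ torsion-free analytic, and so small that $a_{v,K}(Y_i)=a_{v,K_i}(Y_i)$ for $v\le f$. By the choice of $f$,
$$a_{v,K}(Y)\le a_{v,K}(Y_i)\le a_{v,N}(Y)\qquad\text{for all }v\ge 0.$$
On the other hand
$$\sum_vc^va_{v,K}(Y)=\delta_K(Y)\ge\delta_N(Y)=\sum_vc^va_{v,N}(Y).$$
So all these inequalities are equalities. By Lemma \ref{integral}(b), every homomorphism $Y_i\to\BZ_p[[G/K]]$ kills $M/M_i$. Since $\BZ_p[[G/K_i]]$ is the inverse limit of the modules $\BZ_p[[G/K]]$, the result follows.
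\end{proof}

\begin{theorem}\label{approx}
Let $G\in\CR$, let $\Sigma$ be a finite subset of $G\setminus\{1\}$, and let $W_1,\dots,W_r$ be finitely generated $k[[G]]$-modules. Then there is a normal subgroup $K$ such that $G/K$ is free pro-$p$, $K\cap\Sigma=\emptyset$ and $\delta_K(W_j)=\delta_1(W_j)$ for all $j$.
\end{theorem}
\begin{proof}
Let $i$ run over the pairs $(\Sigma',n)$, where $\Sigma'$ is a finite subset of $G\setminus\{1\}$ and $n\ge1$. Take an ultrafilter containing the tails of this directed set, and put $\varepsilon_i=1/n$. Choose epimorphisms $\varphi_i:G\to F_i$ onto free pro-$p$ groups with $\Sigma'\cap\ker\varphi_i=\emptyset$. It suffices to prove that $(\ker\varphi_i)$ dominates $1$. Indeed, $\delta_{\ker\varphi_i}(W_j)\ge\delta_1(W_j)$ and both numbers are integers, so they then agree for almost all $i$.

For a normal subgroup $N$, let $K_i(N)$ be the intersection of those subgroups $\varphi_i^{-1}(F_i^{(m)})$, $m\ge0$, that contain $N$. Thus $K_i(G)=G$, $K_i(1)=\ker\varphi_i$, and $G/K_i(N)\in\CA$ by Lemma \ref{soluble}. By Lemma \ref{formal} and Zorn's lemma there is a normal subgroup $N$ that is minimal subject to
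\begin{equation}\label{minimal}
G/N\in\CA\quad\text{and}\quad(K_i(N))\text{ dominates }N.
\end{equation}
Suppose that $N\ne1$, and put $K_i=K_i(N)$, $R_i=\varphi_i(K_i)$ and $K_i^*=\varphi_i^{-1}([R_i,R_i])$. For almost all $i$ we have $\varphi_i(N)\ne1$. For these $i$ the group $R_i$ is a term of the derived series of $F_i$, and $N\not\le K_i^*$.

Since $K_i^*N\le K_i$, the family $(K_i^*N)$ dominates $N$. Using Lemma \ref{formal} and Zorn's lemma again, choose a subgroup $N'\le N$, normal in $G$, that is minimal subject to the condition that $(K_i^*N')$ dominates $N'$. We claim that for every open subgroup $N_0$ of $N'$ that is normal in $G$,
\begin{equation}\label{fill}
(K_i^*\cap N')N_0=N'\quad\text{for almost all }i.
\end{equation}
The left side takes finitely many values, so it equals a fixed normal subgroup for almost all $i$. If that subgroup is not $N'$, it lies in a subgroup $N''$ of index $p$ in $N'$ that is normal in $G$. By Proposition \ref{step} the family $(K_i^*N'')$ dominates $N''$. This contradicts the minimality of $N'$ and proves (\ref{fill}).

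Let $W=\tilde I(G)$. Let $M$ and $M_i$ be the submodules generated by the elements $h-1$ with $h\in N'$ and with $h\in K_i^*\cap N'$ respectively. By (\ref{fill}) the family $(M_i)$ exhausts $M$. Consider the homomorphism
$$W\to\tilde I(F_i)_{R_i}\simeq\BZ_p[[G/K_i]]^{d_i}$$
induced by $\varphi_i$, where $d_i$ is the rank of $F_i$. By (\ref{magnus}) over $\BZ_p$, for $h\in K_i$ it kills $h-1$ if and only if $h\in K_i^*$. So it kills $M_i$, and by Proposition \ref{kill} it kills $M$ for almost all $i$. Therefore $N'\le K_i^*$ for almost all $i$. In particular $N'\ne N$, and $(K_i^*)$ dominates $N'$. As $K_i(N')\le K_i^*$ for almost all $i$, the family $(K_i(N'))$ dominates $N'$ too.

Let $N^*$ be the intersection of all the $K_i(N')$. Then $N'\le N^*$ and $G/N^*\in\CA$. The module $k[[G/N^*]]$ has $\delta_{K_i(N')}=1$ for all $i$, so it has $\delta_{N'}\ge1$ by domination. This forces $N'=N^*$. Thus $N'$ satisfies (\ref{minimal}), contrary to the minimality of $N$. Hence $N=1$, as required.
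\end{proof}

\section{Affine actions and polynomial functions}\label{sec:affine}

In this section $B$ is any torsion-free pro-$p$ group, $X=k[[B]]^\Lambda$ is a direct product of copies of $k[[B]]$, and $d:B\to X$ is a derivation. The group $B$ acts on the profinite space $X$ by
$$b*x=bx+d(b).$$
We use this affine action to make $C(X)$ a discrete $B$-module, and we write $B_x$ for the stabilizer of $x$. Thus $b\in B_x$ if and only if $d(b)=(1-b)x$.

\begin{theorem}\label{polynomial}
$H^n(B,C(X)/k)=0$ for all $n\ge1$, where $k$ denotes the constant functions.
\end{theorem}
\begin{proof}
Every function in $C(X)$ factors through a finite-dimensional quotient of $X$, and so is a polynomial in continuous linear forms. Hence $C(X)$ is the union of the subspaces $C_m$ of polynomial functions of degree at most $m$. They are $B$-invariant, and $C_0=k$. For a vector space $E$ let $S^m(E)$ be the degree $m$ part of the algebra $\operatorname{Sym}(E)/(\xi^p:\xi\in E)$. Then $C_m/C_{m-1}\simeq S^m(X^\vee)$, where $X^\vee$ is the continuous dual of $X$. Translations act trivially on this quotient, so $B$ acts on it through the linear action on $X$. It suffices to show that $H^n(B,S^m(X^\vee))=0$ for $m,n\ge1$.

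Let $V$ be open and normal in $B$. For $\lambda\in\Lambda$ and $y\in B/V$, let $\xi_{\lambda,y}\in X^\vee$ be the coefficient of $y$ in the image of the $\lambda$th coordinate in $k[B/V]$. These forms are a basis of a subspace $E_V$, and $X^\vee$ is the union of the $E_V$. Therefore
$$H^n(B,S^m(X^\vee))=\varinjlim_VH^n(B/V,S^m(E_V)).$$
The monomials of degree $m$ in the $\xi_{\lambda,y}$ with all exponents less than $p$ form a basis of $S^m(E_V)$, which is permuted by $B/V$.

As $B$ is torsion-free, the compact set $\{b^p:b\notin V\}$ does not contain $1$. So there is an open normal subgroup $V'\le V$ such that all elements of order $p$ of $B/V'$ lie in $V/V'$. The form $\xi_{\lambda,y}$ is the sum of the $\xi_{\lambda,y'}$ over all $y'\in B/V'$ above $y$. Hence the image of $S^m(E_V)$ in $S^m(E_{V'})$ lies in the span of the monomials $\mu$ with the following property: for each $(\lambda,y)$, the total exponent in $\mu$ of the variables above $(\lambda,y)$ is less than $p$.

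Suppose that such a monomial $\mu$ is fixed by an element of order $p$ of $B/V'$. This element lies in $V/V'$, so it permutes the variables above each $(\lambda,y)$, and it does so freely. All the total exponents are then divisible by $p$, hence zero, and $m=0$. Thus for $m\ge1$ these monomials span a free $k[B/V']$-module. The transition map from $V$ to $V'$ factors through the cohomology of this module, and so it is zero for $n\ge1$.
\end{proof}

\begin{cor}\label{localize}
Let $Y$ be a closed $B$-invariant subset of $X$. The natural map $H^n(B,k)\to H^n(B,C(Y))$ is surjective for $n\ge1$. If $B_x$ is procyclic or trivial for every $x\notin Y$, then it is bijective for $n\ge2$.
\end{cor}
\begin{proof}
By Theorem \ref{polynomial} the map $H^n(B,k)\to H^n(B,C(X))$ is surjective for $n\ge1$ and bijective for $n\ge2$. The module $C(Y)$ is the direct limit of the modules $C(Y')$, where $Y'$ runs over the invariant clopen neighbourhoods of $Y$, and $C(X)=C(Y')\oplus C(X\setminus Y')$. So $H^n(B,C(X))\to H^n(B,C(Y))$ is onto, and its kernel is the union of the groups $H^n(B,C(X\setminus Y'))$.

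Assume the condition on stabilizers and let $n\ge2$. For $x\notin Y'$, Shapiro's lemma gives $H^n(B,C(B*x))=H^n(B_x,k)=0$. Hence a class in $H^n(B,C(X\setminus Y'))$ vanishes on an invariant clopen neighbourhood of each orbit. By compactness $X\setminus Y'$ is a finite disjoint union of invariant clopen sets on which the class vanishes. So the class is zero.
\end{proof}

\section{Stable normal subgroups}\label{sec:stable}

From now on $G\in\CR$ and $I=I(G)$. For a submodule $J$ of $I$ and a normal subgroup $N$ put
$$\delta_N(J|I)=\delta_N(I)-\delta_N(I/J)=\lim_U\frac{\dim_k(\text{image of }J\text{ in }I_U)}{[G:U]},$$
where $U$ runs over the open normal subgroups containing $N$.

\begin{lemma}\label{pair}
If $a,b\in G$ do not commute and $H$ is the subgroup they generate, then $\delta_1(I(H,G)|I)>1$.
\end{lemma}
\begin{proof}
Put $J=I(H,G)$. Suppose first that $G$ is free. Then $\delta_N(I)$ does not depend on $N$, so $\delta_N(\,\cdot\,|I)$ can only grow as $N$ decreases. Let $R$ be a term of the lower central series that does not contain $a$. Since $H$ is not nilpotent, there is a non-trivial $h\in H\cap R$. Take a chain of normal subgroups of $G$ descending from $R$ to $1$ with successive indices $p$, and let $V$ be its last term containing $h$. Then $h$ is non-zero in $H_1(V,k)$. By (\ref{magnus}), $h-1$ is non-zero in $I_U$ for some open normal $U\ge V$. Hence $\delta_V(k[[G]](h-1)|I)>0$.

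For every open normal $U\ge V$, the map $I_U\to k[G/U]$ kills $h-1$ and sends $J$ onto a subspace of dimension $[G:U]-[G:UH]$. Since $a$ has infinite order modulo $V$, we conclude that
$$\delta_1(J|I)\ge\delta_V(J|I)\ge1+\delta_V(k[[G]](h-1)|I)>1.$$

In general, apply Theorem \ref{approx} to $\Sigma=\{[a,b]\}$ and the modules $I$ and $I/J$. We get a free quotient $F=G/K$ in which the image $\bar H$ of $H$ is non-abelian, and such that $\delta_1(J|I)=\delta_K(J|I)$. The map $I\to I(F)$ sends $J$ onto $I(\bar H,F)$. So $\delta_K(J|I)\ge\delta_1(I(\bar H,F)|I(F))>1$.
\end{proof}

{\bf Definition.} {\it A normal subgroup $B$ of $G$ is stable if $\delta_B(I)=\delta_1(I)$.}

\medskip
A normal subgroup of $G$ contained in a stable one is stable. Fix a stable subgroup $B\ne1$ and a chain $B=V_0>V_1>\cdots$ of normal subgroups of $G$ with $[V_n:V_{n+1}]=p$ and $\bigcap V_n=1$. Put
$$T_n=\{y\in I:\ \delta_{V_n}(k[[G]]y\,|\,I)=0\}.$$
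This is a submodule of $I$ containing the kernel of $I\to I_{V_n}$. It is closed, because $y\in T_n$ if and only if $\dim_k(I/k[[G]]y)_U\ge[G:U]\,\delta_{V_n}(I)$ for all open normal $U\ge V_n$.

\begin{lemma}\label{derivations}
There is a set $\Lambda$ of derivations $B\to k[[B]]$ with the following property. For every $n$ and every $h\in V_n$, we have $h-1\in T_n$ if and only if $\lambda(h)$ has zero image in $k[B/V_n]$ for all $\lambda\in\Lambda$.
\end{lemma}
\begin{proof}
Choose $u\in V_n\setminus V_{n+1}$ and put $\nu_n=1+u+\dots+u^{p-1}$. We first show that
\begin{equation}\label{norm}
y\in T_n\iff\nu_ny\in T_{n+1}.
\end{equation}
Let $U'\ge V_{n+1}$ be open and normal with $u\notin U'$, and let $U=U'V_n$. The group $U/U'$ is central of order $p$ in $G/U'$, and multiplication by $\nu_n$ induces a $G$-homomorphism $I_U\to I_{U'}$. The dimension of its kernel is the number of Jordan blocks of $u$ on $I_{U'}$ of size less than $p$. This is at most $p\dim_kI_U-\dim_kI_{U'}$. By stability $\delta_{V_n}(I)=\delta_{V_{n+1}}(I)$, so this bound is $o([G:U])$ as $U'$ decreases to $V_{n+1}$. The homomorphism sends the image of $k[[G]]y$ onto the image of $k[[G]]\nu_ny$, and (\ref{norm}) follows.

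Thus $\nu_n$ induces an injection $I/T_n\to I/T_{n+1}$ of profinite vector spaces. Consider the sequences of continuous linear forms $f_n:I/T_n\to k$ such that $f_n=f_{n+1}\circ\nu_n$ for all $n\geq 0$. Continuous linear forms extend along injections, so every such form on any $I/T_n$ is a term of such a sequence. Given a sequence, the maps
$$I\to k[B/V_n],\qquad y\mapsto\sum_{x\in B/V_n}f_n(x^{-1}y)\,x$$
are $B$-homomorphisms, and they are compatible with the projections. Their limit $f:I\to k[[B]]$ gives a derivation $\lambda(b)=f(b-1)$. The set $\Lambda$ of all derivations obtained in this way has the required property.
\end{proof}

Let $d=(\lambda)_{\lambda\in\Lambda}:B\to X=k[[B]]^\Lambda$, and consider the affine action of Section \ref{sec:affine}.

\begin{prop}\label{stabilizers}
(a) Every stabilizer $B_x$ is abelian.

(b) If $A$ is a non-procyclic abelian subgroup of $G$ and $A\cap B\ne1$, then $A\cap B$ fixes exactly one point of $X$.
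\end{prop}
\begin{proof}
(a) Suppose that $H\le B_x$ is generated by two non-commuting elements, and put $J=I(H,G)$. By Lemma \ref{pair} and (\ref{continuity}), $\delta_{V_n}(J|I)>1$ for some $n$. Put $H_0=H\cap V_n$ and $J_0=I(H_0,G)$. For $h\in H_0$ we have $d(h)=(1-h)x$, and so $h-1\in T_n$ by Lemma \ref{derivations}. The group $H_0$ is open in $H$, hence finitely generated. Therefore $\delta_{V_n}(J_0|I)=0$.

The module $J/J_0$ is induced from the $H$-module $I(H/H_0)$. So for every open normal $U\ge V_n$ with $U\cap H=H_0$,
$$\dim_k(J/J_0)_U=[G:UH]\,([H:H_0]-1)<[G:U].$$
Hence $\delta_{V_n}(J|I)\le\delta_{V_n}(J_0|I)+1=1$, a contradiction.

(b) For any subgroup $H\le B$, the $k[[H]]$-module $X$ is a product of copies of $k[[H]]$. Hence $h-1$ is injective on $X$ for $h\ne1$, and $h$ fixes at most one point. As $A$ is abelian, it suffices to find one non-trivial element of $A\cap B$ with a fixed point.

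Suppose that $A\cap B$ is not procyclic. Then it contains elements $g,h$ generating a subgroup $H\simeq\BZ_p^2$. We have $(g-1)d(h)=(h-1)d(g)$, and $k[[H]]$ is the ring of power series in $g-1$ and $h-1$. So $d(h)\in(h-1)X$, and $h$ has a fixed point.

Suppose now that $A\cap B$ is generated by $h$. Then $A/(A\cap B)$ is infinite. Fix $n$ and let $q$ be the order of $h$ modulo $V_n$. Let $U\ge V_n$ be open and normal. For $a\in A$ the element $(a-1)(h^q-1)=(h^q-1)(a-1)$ is zero in $I_U$. So the image of $h^q-1$ in $I_U$ is fixed by $A$, and it generates a submodule of dimension at most $[G:AU]$. Since $AV_n/V_n$ is infinite, $h^q-1\in T_n$. By Lemma \ref{derivations}, for every $\lambda\in\Lambda$ the element
$$\lambda(h^q)=(1+h+\dots+h^{q-1})\lambda(h)$$
has zero image in $k[B/V_n]$. This is a free module over the cyclic group generated by $hV_n$, so the image of $\lambda(h)$ lies in $(h-1)k[B/V_n]$. As $n$ is arbitrary, compactness gives $\lambda(h)\in(h-1)k[[B]]$. Again $h$ has a fixed point.
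\end{proof}

Let $\CP$ be a set of representatives of the conjugacy classes of non-procyclic maximal abelian subgroups of $G$. For a normal subgroup $B$ put $\CP(B)=\{A\in\CP:A\cap B\ne1\}$. For $A\in\CP$, the Mackey formula and Shapiro's lemma give
$$H^n(B,C(G/A))\simeq C\big(G/AB,\,H^n(A\cap B,k)\big),$$
since $A$ acts trivially on $H^n(A\cap B,k)$. The natural map from $H^n(B,k)$ to this group is $G$-equivariant. It sends a class to the function whose value at $gAB$ is the pullback of the class along $A\cap B\to B$, $a\mapsto gag^{-1}$.

\begin{theorem}\label{cohomology}
Let $B$ be a stable normal subgroup of $G\in\CR$, and let $A_1,\dots,A_s$ be distinct members of $\CP(B)$, where $s\ge0$. Then the natural map
$$H^n(B,k)\to\bigoplus_{j=1}^sC\big(G/A_jB,\,H^n(A_j\cap B,k)\big)$$
is surjective for $n\ge1$. If $\CP(B)=\{A_1,\dots,A_s\}$, it is bijective for $n\ge2$.
\end{theorem}
\begin{proof}
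We may assume that $B\ne1$. By Proposition \ref{stabilizers}(b) we can define a map $\bigsqcup_jG/A_j\to X$ by sending $gA_j$ to the fixed point of $gA_jg^{-1}\cap B$. This map is $B$-equivariant, and it is continuous because its graph is closed. If $gA_j$ is sent to $x$, then by Proposition \ref{stabilizers}(a) and Lemma \ref{csa} the group $gA_jg^{-1}$ is the unique maximal abelian subgroup containing $B_x$. Since $A_j$ is its own normalizer, $x$ determines $j$ and $gA_j$. So the map is a homeomorphism onto a closed invariant subset $Y$.

Suppose that $\CP(B)=\{A_1,\dots,A_s\}$. A non-trivial, non-procyclic stabilizer $B_x$ is abelian, so it lies in some $gA_jg^{-1}\cap B$. It fixes only one point, and therefore $x\in Y$. Both assertions now follow from Corollary \ref{localize}.
\end{proof}

Dualizing the case $n=1$, we get an embedding of $k[[G/B]]$-modules
\begin{equation}\label{embedding}
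\bigoplus_{j=1}^sk[[G/A_jB]]\hot_k H_1(A_j\cap B,k)\ \hookrightarrow\ H_1(B,k),
\end{equation}
where $G$ acts trivially on $H_1(A_j\cap B,k)$.

\section{Free-by-(torsion-free nilpotent) pro-$p$ groups}\label{sec:fp}

\begin{theorem}\label{freenilpotent}
Every $G\in\CR$ has a stable normal subgroup $B$ such that $B$ is free pro-$p$ and $G/B$ is torsion-free nilpotent.
\end{theorem}
\begin{proof}
The normal subgroups $N$ with torsion-free nilpotent quotient form a downward directed family with trivial intersection, and $\delta_N(I)$ is an integer for each of them. By (\ref{continuity}) one of them, say $N$, is stable.

By (\ref{magnus}), $H_1(N,k)$ is a submodule of the finitely generated $k[[G/N]]$-module $I_N$. So it is Noetherian. By (\ref{embedding}) the set $\CP(N)$ is finite, and for each $A\in\CP(N)$ the module $k[[G/AN]]\hot_kH_1(A\cap N,k)$ is finitely generated. Taking coinvariants we see that $A\cap N$ is finitely generated. Hence $A$ has finite rank.

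Among the subgroups $B\le N$ in the family, choose one for which the sum of the ranks of the groups $A\cap B$, $A\in\CP(N)$, is smallest. As the groups $A/(A\cap B)$ are torsion-free, the intersections $A\cap B$ do not change if $B$ is decreased further within the family. So they are trivial. Thus $B$ is stable and $\CP(B)$ is empty. By Theorem \ref{cohomology} we have $H^2(B,k)=0$, that is, $B$ is free pro-$p$.
\end{proof}

\begin{cor}\label{fp}
Every $G\in\CR$ is of type $FP_\infty$ and has finite cohomological dimension. Every finitely generated subgroup of $G$ is finitely presented.
\end{cor}
\begin{proof}
Let $B$ be as in Theorem \ref{freenilpotent} and put $Q=G/B$. The modules $H_0(B,k)$ and $H_1(B,k)$ are finitely generated over the Noetherian ring $k[[Q]]$, and $H_n(B,k)=0$ for $n\ge2$. So all the groups $H_m(Q,H_n(B,k))$ are finite, and only finitely many of them are non-zero. By the Lyndon--Hochschild--Serre spectral sequence the same is true of the groups $H_n(G,k)$. This proves the first assertion. The second follows, since $\CR$ is closed under taking finitely generated subgroups.
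\end{proof}

\section{Abelian subgroups and cohomological dimension}\label{sec:cd}

\begin{prop}\label{finite}
Let $G\in\CR$. Then $\CP$ is finite and its members have finite rank. If $r_1,\dots,r_s$ are their ranks, then $\sum_j(r_j-1)\le\dim_kH_2(G,k)$.
\end{prop}
\begin{proof}
Let $A_1,\dots,A_s$ be any distinct members of $\CP$. By Theorem \ref{approx} there is a stable subgroup $K$ that contains no $A_j$ and for which $F=G/K$ is free. The image of $A_j$ in $F$ is isomorphic to $\BZ_p$. Hence $A_j\simeq(A_j\cap K)\times\BZ_p$ and $A_j\in\CP(K)$.

Since $\cd F\le1$, the functor $H_1(F,-)$ is left exact. Applying it to (\ref{embedding}) and using Shapiro's lemma, we get an embedding
$$\bigoplus_{j=1}^sH_1(A_j\cap K,k)\hookrightarrow H_1(F,H_1(K,k)).$$
By the spectral sequence the right side is a quotient of $H_2(G,k)$, which is finite by Corollary \ref{fp}. All the assertions follow.
\end{proof}

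\begin{theorem}\label{structure}
Let $G\in\CR$ and $\CP=\{A_1,\dots,A_s\}$, with $A_j\simeq\BZ_p^{r_j}$. Then $G=K\rtimes F$, where
$$K=E\amalg\coprod_{j=1}^s\ \coprod_{g\in\Omega_j}g(A_j\cap K)g^{-1},$$
$E$ and $F$ are free pro-$p$, $A_j\cap K\simeq\BZ_p^{r_j-1}$, and $\Omega_j$ is a closed set of coset representatives of $A_jK$ in $G$. If $G$ is not free, then $\cd G=\max\{2,r_1,\dots,r_s\}$.
\end{theorem}
\begin{proof}
Take $K$ and $F$ as in the last proof, so that $\CP(K)=\CP$. The extension splits because $F$ is free. Let $\Omega_j$ be the image of a continuous section of $G\to G/A_jK$. Put $\Pi=\coprod_j\coprod_{g\in\Omega_j}(A_j\cap K)$, and let $\Pi\to K$ be the homomorphism given by $a\mapsto gag^{-1}$ on the factor indexed by $g$.

By Theorems \ref{freeprod}(a) and \ref{cohomology}, the map $H^n(K,k)\to H^n(\Pi,k)$ is surjective for $n=1$ and bijective for $n\ge2$. So $H_1(\Pi,k)$ embeds in $H_1(K,k)$; choose a closed complement. By projectivity there are a free pro-$p$ group $E$ and a homomorphism $E\to K$ that maps $H_1(E,k)$ isomorphically onto this complement. By Theorem \ref{freeprod}(b) the map $E\amalg\Pi\to K$ is an isomorphism.

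Put $r=\max\{2,r_1,\dots,r_s\}$. By Theorem \ref{cohomology} we have $H^r(K,k)=0$. Hence $\cd G\le\cd K+\cd F\le r$. If $G$ is not free, the opposite inequality is clear.
\end{proof}

\section{Euler characteristic and finitely generated normal subgroups}\label{sec:euler}

By Corollary \ref{fp}, the Euler characteristic $\chi(G)=\sum_n(-1)^n\dim_kH_n(G,k)$ is defined for every $G\in\CR$. In this section $d(U)$ denotes the minimal number of generators of $U$.

\begin{theorem}\label{euler}
Let $G\in\CR$ be non-trivial. Then
$$-\chi(G)=\inf_U\frac{d(U)-1}{[G:U]},$$
where $U$ runs over the open normal subgroups. Moreover $\chi(G)\le0$, with equality if and only if $G$ is abelian.
\end{theorem}
\begin{proof}
Let $B$ be as in Theorem \ref{freenilpotent}. The minimal free resolution of $k$ over $k[[G]]$ is finite. Its $B$-coinvariants form a complex of free $k[[G/B]]$-modules with homology $H_*(B,k)$. Taking ranks over $k[[G/B]]$ and using (\ref{magnus}), we get
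$$\chi(G)=\rk H_0(B,k)-\rk H_1(B,k)=1-\rk I_B=1-\delta_1(I).$$
By (\ref{magnus}) again, $\dim_kI_U=d(U)-1+[G:U]$. This gives the formula. If $G$ is abelian then $\chi(G)=0$. Otherwise $\delta_1(I)>1$ by Lemma \ref{pair}.
\end{proof}

\begin{cor}
Let $G\in\CR$ be non-abelian, and suppose that all its abelian subgroups are procyclic. Then $G$ is free-by-free, $\cd G\le2$, and $G$ has deficiency at least $2$.
\end{cor}
\begin{proof}
The first two assertions are the case $s=0$ of Theorem \ref{structure}. The deficiency is then $1-\chi(G)\ge2$.
\end{proof}

\begin{theorem}\label{normal}
Let $G\in\CR$ be non-abelian. Then every non-trivial finitely generated normal subgroup $N$ of $G$ is open.
\end{theorem}
\begin{proof}
Let $U$ be open and normal. Schreier's inequality, applied to $U\cap N\le N$ and to $UN/N\le G/N$, gives
$$\frac{d(U)}{[G:U]}\le\frac{d(N)}{[G:UN]}+\frac{d(G)}{[N:U\cap N]}.$$
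The group $N$ is infinite, as $G$ is torsion-free. If $G/N$ were infinite too, the right side would tend to $0$. This contradicts Theorem \ref{euler}.
\end{proof}

\begin{cor}
Let $H$ be a non-trivial finitely generated subgroup of $G\in\CR$. If $N_G(H)$ is non-abelian, then $[N_G(H):H]\le|\chi(H)|$.
\end{cor}
\begin{proof}
The group $N_G(H)$ is the directed union of its finitely generated non-abelian subgroups $H'$ containing $H$. By Theorem \ref{normal}, $H$ is open in each $H'$. So $\chi(H)=[H':H]\chi(H')$, and $\chi(H')\le-1$ by Theorem \ref{euler}.
\end{proof}

\section{Open questions}

The following questions about a group $G\in\CR$ are not settled by our methods. The first two were asked for the class $\mathcal L$ in \cite{KZ1}.

\medskip
1. Is each finitely generated subgroup of $G$ a retract of an open subgroup?

2. Does $G$ have the Howson property?

3. If all abelian subgroups of $G$ are procyclic, is $G$ virtually free-by-procyclic?

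4. Which of the groups $K\rtimes F$ of the form given in Theorem \ref{structure} are fully residually free?

\end{document}
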